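\documentclass{article}

\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage[small]{titlesec}

\newcommand{\ghat}{\hat{g}}
\newcommand{\nhat}{\hat{\nabla}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}

\begin{document}

\centerline{\bf \large Interior estimates for the Ricci-DeTurck flow without smallness}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that in every dimension a local two-sided bound on a solution of the Ricci-DeTurck flow, with an arbitrary constant, controls all of its derivatives. On closed manifolds, given the lower bound, the derivatives at each point are controlled by a power of the volume form at that point.
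\end{abstract}

\section{Introduction}

Let $(M,\ghat)$ be a Riemannian manifold of dimension $n\ge 2$. Consider a smooth solution $g=g(t)$ of the Ricci-DeTurck flow \cite{D} with background metric $\ghat$:
\begin{equation} \label{rdf}
\partial_t g=-2\Ric(g)+\mathcal{L}_W g, \qquad W^k=g^{ij}(\Gamma_{ij}^k-\hat{\Gamma}_{ij}^k).
\end{equation}
In terms of the covariant derivative $\nhat$ of $\ghat$, this is a strictly parabolic system of the form
\begin{equation} \label{system}
\partial_t g=g^{ij}\nhat_i\nhat_j g+g^{-1}*g^{-1}*\nhat g*\nhat g+g^{-1}*g*\widehat{\Rm},
\end{equation}
where $*$ stands for a linear combination of contractions (see \cite{Shi}).

Let $B_r$ be a $\ghat$-ball of radius $r$ with compact closure, and choose constants $A_k$ so that $|\nhat^k\widehat{\Rm}|_{\ghat}\le A_k r^{-k-2}$ on $B_r$ for $k\ge 0$. We prove the following interior estimate.

\begin{theorem} \label{local}
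Suppose that for some $N\ge 1$,
\begin{equation} \label{assume}
\frac1N\ghat\le g\le N\ghat \quad \textrm{on } B_r\times(0,T].
\end{equation}
Then for every $m\ge 1$ there is a constant $C_m$, determined by $m$, $n$, $N$ and the $A_k$, for which
\begin{equation} \label{localest}
|\nhat^m g|_{\ghat}\le C_m\left(\frac1{r^2}+\frac1t\right)^{m/2} \quad \textrm{on } B_{r/2}\times(0,T].
\end{equation}
\end{theorem}

Here $N$ is arbitrary. For $N\le 1+\varepsilon(n)$ such estimates go back to Shi \cite{Shi} and Simon \cite{Si} (see also Koch-Lamm \cite{KL}), and they underlie the use of (\ref{rdf}) to smooth metrics of low regularity. For large $N$, estimates have been obtained under an additional integral hypothesis on the derivatives of the metric. Lamm-Simon \cite{LS} use a locally small $W^{2,2}$ norm in dimension four, Chu-Lee \cite{CL} use a small scale-invariant $L^n$ norm of $\nhat g$, and Lee-Liu \cite{LL} use a Morrey condition. To our knowledge it has remained open whether (\ref{assume}) is enough by itself, as the corresponding bound is for the K\"ahler-Ricci flow (see for example \cite{SW}). The general shape of (\ref{system}) does not decide this. The harmonic map heat flow into a sphere is also quadratic in the gradient, and its solutions are bounded but can blow up \cite{CDY}.

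By Theorem \ref{local}, a solution on a closed manifold continues for as long as it stays uniformly equivalent to $\ghat$. Letting $r$ and $t$ tend to infinity, we also see that an ancient solution on $\R^n$ which is uniformly equivalent to the Euclidean background is constant.

The constants in (\ref{localest}) come from a compactness argument. On closed manifolds we obtain a polynomial estimate, which moreover needs an upper bound for the metric at only one point. To state it, recall \cite{H1} that if the diffeomorphisms $\Phi_t$ solve $\partial_t\Phi=-W\circ\Phi$, then $h(t)=\Phi_t^*g(t)$ and $\Phi$ satisfy the Ricci flow and the harmonic map heat flow:
\begin{equation} \label{coupled}
\partial_t h=-2\Ric(h), \qquad \partial_t\Phi=\Delta_{h,\ghat}\Phi.
\end{equation}
The next result applies to solutions of (\ref{coupled}) whether or not the maps $\Phi_t$ are invertible.

\begin{theorem} \label{jacobian}
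Let $M$ and $(Y,\ghat)$ be closed manifolds of dimension $n$. Let $h(t)$ and $\Phi_t:M\to Y$ solve (\ref{coupled}) for $t\in[0,T]$, with $\Phi_t^*\ghat\le h(t)$, and write $J=|\det d\Phi|\in[0,1]$. There are constants $\alpha=\alpha(n)>0$ and $C_m=C_m(\ghat)$ such that, at every point where $\rho=J^{\alpha}\min(1,\sqrt t)$ is positive,
\begin{enumerate}
\item[(i)] $|\Rm(h)|\le C_0\,\rho^{-2}$.
\item[(ii)] $|\nabla^m\Rm(h)|\le C_m\,\rho^{-m-2}$ and $|\nabla^m d\Phi|\le C_m\,\rho^{-m}$ for $m\ge1$.
\end{enumerate}
\end{theorem}

No bound on the curvature, volume or entropy of $h(0)$ is assumed. For the Ricci-DeTurck flow this has the following consequence.

\begin{corollary} \label{volume}
Let $M$ be closed and let $g$ solve (\ref{rdf}) on $M\times[0,T)$, with $T<\infty$ and $g\ge\frac1N\ghat$. Write $v=dV_g/dV_{\ghat}$. There are $\beta,\gamma>0$ depending only on $n$ with these properties.
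\begin{enumerate}
\item[(i)] $|\nhat^m g|_{\ghat}\le C_m\,v^{\beta m}\min(1,t)^{-m/2}$ for $m\ge1$, where $C_m=C_m(N,\ghat)$.
\item[(ii)] As $t\to T$, $g(t)$ converges smoothly to a metric away from a closed set $\Sigma$ of upper Minkowski dimension at most $n-\gamma$. On $\Sigma\times[T/2,T)$ we have $v\ge c\,(T-t)^{-\gamma}$ for some $c>0$.
\item[(iii)] If $v$ stays bounded in $L^p(\ghat)$ for some $p\in(n/\gamma,\infty]$, then the flow extends past $T$.
\end{enumerate}
\end{corollary}

The lower bound on $g$ is often automatic. If $\ghat$ has sectional curvature at most $\kappa\ge0$, it holds for some $N$ whenever $2\kappa T\max_M\tr_{g(0)}\ghat<1$ (see (\ref{bochnermap}) below). Thus over a nonpositively curved background the flow can stop only if its volume form blows up. We do not claim that an upper bound on $g$ is preserved.

Theorem \ref{jacobian} also has an application to the Ricci flow itself.

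\begin{corollary} \label{torus}
There are $C,q>0$ depending only on $n$ such that the following holds. Let $h(t)$, $t\in[0,T)$, be a maximal Ricci flow on a closed oriented $n$-manifold $M$, and suppose that $(M,h(0))$ has a smooth $1$-Lipschitz map of nonzero degree to $\R^n/\Z^n$. If
\begin{equation} \label{slow}
t\ge C\vol(M,h(t))^q \quad\textrm{for some } t<T,
\end{equation}
then $M$ is diffeomorphic to a torus, $T=\infty$, and the flow converges to a flat metric.
\end{corollary}

The Lipschitz condition can always be arranged by scaling. Hence an immortal Ricci flow on an $n$-torus either converges to a flat metric or has volume at least $c\,t^{1/q}$, with no assumption on its curvature or diameter. Convergence on the $3$-torus is treated by Lott \cite{Lo}, and the interest of Corollary \ref{torus} lies in dimensions $n\ge4$.

Both theorems rest on the same observation. For a Euclidean background the components of $\Phi$ solve the heat equation of $h(t)$, and the Gram matrix of their gradients is $g^{-1}\circ\Phi$. The average of this matrix against a conjugate heat kernel is monotone in the scale. Bounds on its determinant therefore force it to be almost stationary at some scale, and there the pointed entropy must be almost zero. For manifolds with a lower Ricci bound, related ideas appear in the work of Cheeger-Colding-Minicozzi \cite{CCM} on harmonic functions of linear growth and of De Philippis and N\'u\~nez-Zimbr\'on \cite{DN} on harmonic functions at singular points. The idea of renormalizing a map by a different matrix at each scale is taken from Cheeger-Naber \cite{CN}; for versions on noncollapsed Ricci flows see \cite{FL, Gi}.

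All manifolds are connected. We reserve $h$ for solutions of the Ricci flow and their time slices, and write $\Box=\partial_t-\Delta_{h(t)}$. Positive constants $C$ and $c$ may change from one occurrence to the next.

Section \ref{secent} contains the entropy estimate. Theorem \ref{local} is proved in Section \ref{seclocal}, and the two parts of Theorem \ref{jacobian} in Sections \ref{seccurv} and \ref{sechigh}. The corollaries are deduced in Sections \ref{secvol} and \ref{sectorus}.

\section{Bound on the entropy} \label{secent}

The aim of this section is to show that $n$ independent functions with small Hessians force the pointed Nash entropy to be close to zero. A result of this kind was proved by Bamler \cite[Section 14]{B2} for almost static flows with an entropy bound, and Chow-Koirala \cite[Section 9]{CK} removed those two assumptions on closed manifolds. We need noncompact manifolds as well, and give a direct argument on a single time slice.

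Let $h(t)$ be a Ricci flow whose time slices are complete with uniformly bounded geometry. Fix $(x_0,t_0)$. For $\tau>0$, the conjugate heat kernel based at $(x_0,t_0)$ defines a probability measure and the pointed Nash entropy,
\[
d\nu_\tau=(4\pi\tau)^{-n/2}e^{-f}dV_{h(t_0-\tau)}, \qquad \cN(\tau)=\int f\,d\nu_\tau-\frac n2.
\]
Quantities integrated against $\nu_\tau$ are evaluated at time $t_0-\tau$, and $\nu_0$ is the unit mass at $x_0$. If $u$ is bounded with bounded derivatives then
\begin{equation} \label{duality}
\frac{d}{d\tau}\int u\,d\nu_\tau=-\int\Box u\,d\nu_\tau.
\end{equation}
We use the following known results, in which $R$ denotes the scalar curvature.

\begin{enumerate}
\item[(a)] (Perelman \cite{P}; see \cite[Sections 1.1 and 2.2]{HN}.) The function $\cN$ is nonpositive and nonincreasing. If $\cN(\tau)=0$ then on $[t_0-\tau,t_0]$ the flow is static Euclidean space. Moreover the pointed $\mathcal{W}$-entropy is at most $\cN$, that is,
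\[
\tau\int(|\nabla f|^2+R)\,d\nu_\tau\le\frac n2.
\]
\item[(b)] (Hein-Naber \cite[Sections 1.2 and 3.1]{HN}.) For $u\in C_c^\infty(M)$ with mean $\bar u$,
\[
\int(u-\bar u)^2\,d\nu_\tau\le2\tau\int|\nabla u|^2\,d\nu_\tau.
\]
By cutting off and truncating, every locally Lipschitz $u$ with $|\nabla u|\in L^2(\nu_\tau)$ lies in $L^2(\nu_\tau)$ and satisfies the same inequality.
\item[(c)] (Bamler \cite[Section 10]{B1}, improving \cite{HN}.) There is $\varepsilon_0=\varepsilon_0(n)\in(0,1)$ such that if $M$ is closed and $\cN(\tau)\ge-\varepsilon_0$, then for $0<\sigma\le\varepsilon_0\sqrt\tau$,
\[
|\Rm|\le\sigma^{-2}\quad\textrm{on } B_{h(t_0)}(x_0,\sigma)\times[t_0-\sigma^2,t_0].
\]
\end{enumerate}

We begin by noting that the sharp Euclidean logarithmic Sobolev inequality can be pulled back by a map which is not injective.

\begin{lemma} \label{lsi}
Let $F:\Omega\to\R^n$ be a local diffeomorphism, and give $\Omega$ the pullback $h_0$ of the Euclidean metric. If $\varphi\in C_c^\infty(\Omega)$ and $\mu=\int\varphi^2dV_{h_0}$, then
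\begin{equation} \label{gross}
\int\varphi^2\log\varphi^2\,dV_{h_0}\le2\int|d\varphi|_{h_0}^2\,dV_{h_0}-\Big(n+\frac n2\log2\pi\Big)\mu+\mu\log\mu.
\end{equation}
\end{lemma}

\begin{proof}
For compactly supported Lipschitz functions on $\R^n$ this is Gross's inequality \cite{Gr}. Define
\[
\psi(y)=\Big(\sum_{x\in F^{-1}(y)}\varphi(x)^2\Big)^{1/2}.
\]
Since $\varphi$ has compact support, near any point of $\R^n$ the function $\psi$ is the length of a vector $(\varphi\circ s_1,\ldots,\varphi\circ s_k)$, where the $s_i$ are finitely many local inverses of $F$. Hence $\psi$ is Lipschitz with compact support, and almost everywhere
\[
|d\psi|^2\le\sum_{F^{-1}(y)}|d\varphi|_{h_0}^2, \qquad \psi^2\log\psi^2\ge\sum_{F^{-1}(y)}\varphi^2\log\varphi^2.
\]
Also $\int\psi^2dy=\mu$. The inequality for $\psi$ thus implies (\ref{gross}).
\end{proof}

For a smooth map $F=(F^1,\ldots,F^n):M\to\R^n$, define the positive semidefinite matrices
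\begin{equation} \label{matrices}
a^{ij}=\langle\nabla F^i,\nabla F^j\rangle, \quad E^{ij}=\int a^{ij}\,d\nu_\tau, \quad H^{ij}=\int\langle\nabla^2F^i,\nabla^2F^j\rangle\,d\nu_\tau.
\end{equation}

\begin{proposition} \label{entropy}
For every $\varepsilon>0$ there is $\delta=\delta(n,\varepsilon)>0$ with the following property. Suppose that for some $\tau>0$ the matrices $E$ and $H$ are finite, $E$ is positive definite, and
\begin{equation} \label{goodscale}
2\tau\tr(E^{-1}H)\le\delta, \qquad 2\tau R(\cdot,t_0-\tau)\ge-\delta.
\end{equation}
Then $\cN(\tau)\ge-\varepsilon$.
\end{proposition}

\begin{proof}
In this proof $C$ depends only on $n$, and $\delta$ is small. The statement is unchanged by parabolic rescaling and by composing $F$ with an invertible linear map. So we may take $\tau=1/2$ and $E=I$. Write $\nu=\nu_{1/2}$ and $h=h(t_0-1/2)$. Then (b) holds with constant $1$, and by (a) and (\ref{goodscale}),
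\begin{equation} \label{normalized}
\int|\nabla^2F|^2\,d\nu\le\delta, \qquad \int|\nabla f|^2\,d\nu\le n+\delta.
\end{equation}

We first show that $a$ is close to $I$ in the mean. For a unit vector $\xi\in\R^n$ let $w=|\nabla(\xi\cdot F)|$. Then $\int w^2d\nu=1$ and $|\nabla w|\le|\nabla^2F|$. The mean $\bar w$ lies in $[0,1]$, and $1-\bar w^2\le\delta$ by (b). Hence $\int(w-1)^2d\nu=2(1-\bar w)\le2\delta$, and the Cauchy-Schwarz inequality gives $\int|w^2-1|\,d\nu\le2\sqrt{2\delta}$. By polarization,
\begin{equation} \label{amean}
\int|a-I|\,d\nu\le C\sqrt\delta,
\end{equation}
where we use the Hilbert-Schmidt norm.

Put $\theta=\delta^{1/4}$. Fix a smooth $\zeta:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and let $\chi=\zeta(|a-I|/\theta)$. On the support of $\chi$ we have $|\nabla a|\le C|\nabla^2F|$. Thus (\ref{normalized}) and (\ref{amean}) give
\begin{equation} \label{chi}
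\nu(\{\chi<1\})\le C\theta, \qquad \int|\nabla\chi|^2\,d\nu\le C\theta^2.
\end{equation}
If $M$ is noncompact, we multiply $\chi$ by a cut-off function which equals $1$ on a large ball and has gradient at most $\theta$. This preserves (\ref{chi}) and makes the support of $\chi$ compact.

On the open set $\Omega=\{|a-I|<3\theta\}$ the map $F$ is a local diffeomorphism, and $(1-3\theta)h\le h_0\le(1+3\theta)h$. We apply Lemma \ref{lsi} to $\varphi=(2\pi)^{-n/4}\chi e^{-f/2}$. Writing $b=\chi^2\sqrt{\det a}$, we have $\varphi^2dV_{h_0}=b\,d\nu$ and
\begin{equation} \label{bclose}
0\le b\le C, \qquad |\mu-1|\le\int|b-1|\,d\nu\le C\theta.
\end{equation}
By (\ref{normalized}) and (\ref{chi}),
\[
2\int|d\varphi|_{h_0}^2\,dV_{h_0}\le2(1+C\theta)\int\big|\nabla\chi-\tfrac12\chi\nabla f\big|^2d\nu\le\frac n2+C\theta.
\]
The terms containing $\log2\pi$ on the two sides of (\ref{gross}) cancel, leaving
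\[
\int b\log\chi^2\,d\nu-\int bf\,d\nu\le\frac n2+C\theta-n\mu+\mu\log\mu\le-\frac n2+C\theta.
\]
The first integrand is bounded and vanishes where $\chi=1$, so its integral is at least $-C\theta$. Therefore $\int bf\,d\nu\ge n/2-C\theta$.

It remains to remove the weight $b$. By (b) and (\ref{normalized}), $\int(f-\bar f)^2d\nu\le n+\delta$. Together with (\ref{bclose}) this gives
\[
\mu\bar f=\int bf\,d\nu-\int(b-1)(f-\bar f)\,d\nu\ge\frac n2-C\sqrt\theta.
\]
Dividing by $\mu$, we conclude that $\cN(1/2)=\bar f-n/2\ge-C\delta^{1/8}$.
\end{proof}

We will find scales satisfying (\ref{goodscale}) by letting $F$ depend on time. Along the Ricci flow the Bochner formula contains no curvature term, and reads
\begin{equation} \label{bochner}
\Box a^{ij}=-2\langle\nabla^2F^i,\nabla^2F^j\rangle+\langle\nabla\Box F^i,\nabla F^j\rangle+\langle\nabla F^i,\nabla\Box F^j\rangle.
\end{equation}

\section{Local bound on the derivatives of the metric} \label{seclocal}

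Theorem \ref{local} will follow by a blow-up argument from a Liouville theorem, which we prove first. We identify metrics on subsets of $\R^n$ with their matrices of components, and write $\partial$ for spatial coordinate derivatives.

\begin{proposition} \label{liouville}
Let $g$ solve (\ref{rdf}) on $\R^n\times(-\infty,0]$ with Euclidean background. Suppose that $N^{-1}I\le g\le NI$ and that $\partial^kg$ is bounded for each $k$. Then $g$ is constant.
\end{proposition}

\begin{proof}
The vector field $-W$ is bounded with bounded derivatives, so it generates diffeomorphisms $\Phi_t$ for $t\le0$, with $\Phi_0$ the identity. Then $h(t)=\Phi_t^*g(t)$ is a complete ancient Ricci flow with uniformly bounded geometry. The maximum principle gives $R(\cdot,t)\ge-n/(2(t-s))$ for all $s<t$, and so $R\ge0$.

Take $F=\Phi$ and base the conjugate heat kernel at $(0,0)$. By (\ref{coupled}) we have $\Box F=0$. The matrix $a=g^{-1}\circ\Phi$ has bounded derivatives, and $N^{-1}I\le E(\tau)\le NI$. Equations (\ref{duality}) and (\ref{bochner}) give $E'=2H$. Hence
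\[
\int_0^\infty2\tr(E^{-1}H)\,d\tau=\int_0^\infty(\log\det E)'\,d\tau\le2n\log N.
\]
The integrand is nonnegative, so $2\tau\tr(E^{-1}H)\to0$ along some sequence $\tau_k\to\infty$. Proposition \ref{entropy} implies that $\cN(\tau_k)\to0$. By (a), $\cN$ vanishes identically and $h(t)$ is static Euclidean space.

In Euclidean coordinates for $h$, the first derivatives of $F$ are bounded ancient solutions of the ordinary heat equation. They are therefore constant, and so are $a$ and $g$.
\end{proof}

Write $Q_s(y,t)=\{|y'-y|<s\}\times(t-s^2,t]$ and $Q_s=Q_s(0,0)$. Let $(x,t)$ be a point of $B_{r/2}\times(0,T]$, and put $s=c\min(r,\sqrt t)$ with $c=c(n,A_0)\le1/4$ small. Pull back $g$ and $\ghat$ by $y\mapsto\exp_x(sy)$, using the exponential map of $\ghat$ and an orthonormal basis at $x$. Multiply both metrics by $s^{-2}$, and translate and rescale time accordingly. We obtain a smooth solution of (\ref{rdf}) on $\overline{Q_1}$ with
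\begin{equation} \label{reduced}
\tfrac12I\le\ghat\le2I, \qquad |\partial^k\ghat|\le A_k', \qquad \tfrac1{2N}I\le g\le2NI.
\end{equation}
Here the $A_k'$ are determined by $n$ and the sequence $(A_k)$, by the usual estimates in normal coordinates \cite[Section 4]{H2}. It is enough to bound $|\partial^mg|(0,0)$ for all solutions satisfying (\ref{reduced}).

It is well known that only the case $m=1$ is at issue (compare \cite[Lemma 2.1]{CL}). Indeed, suppose that (\ref{reduced}) holds and $\partial g$ is bounded on some cylinder. By (\ref{system}), $(\partial_t-g^{ij}\partial_i\partial_j)g_{kl}$ is then bounded for each $k,l$. The Krylov-Safonov estimate gives a H\"older bound for $g$, interior $L^p$ estimates give a H\"older bound for $\partial g$, and Schauder estimates bound all derivatives of $g$ on any smaller cylinder (see \cite{Li} for these results).

Define $d(y,t)=1-\max(|y|,\sqrt{-t})$ on $\overline{Q_1}$. We claim that $d\,|\partial g|$ is bounded in terms of the constants in (\ref{reduced}). By the previous paragraph, this will prove the theorem.

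If the claim fails, there are solutions $g_j$ with backgrounds $\ghat_j$ satisfying (\ref{reduced}) for which the maximum of $d\,|\partial g_j|$ tends to infinity. Let it be attained at $(y_j,t_j)$, and put $d_j=d(y_j,t_j)$ and $\lambda_j=|\partial g_j|(y_j,t_j)$. Then $\lambda_j\ge d_j\lambda_j\to\infty$. On $Q_{d_j/2}(y_j,t_j)$ we have $d\ge d_j/2$, and hence $|\partial g_j|\le2\lambda_j$. The matrices
\[
\tilde g_j(y,t)=g_j(y_j+\lambda_j^{-1}y,\ t_j+\lambda_j^{-2}t)
\]
solve (\ref{rdf}) on $Q_{d_j\lambda_j/2}$ with background $\ghat_j(y_j+\lambda_j^{-1}y)$. They satisfy $|\partial\tilde g_j|\le2$ and $|\partial\tilde g_j|(0,0)=1$. The Christoffel symbols of the backgrounds tend to zero with all their derivatives.

Applying the interior estimates above on unit cylinders, we find a subsequence which converges smoothly on compact subsets of $\R^n\times(-\infty,0]$. The limit satisfies the hypotheses of Proposition \ref{liouville}, with $2N$ in place of $N$, but has $|\partial g|(0,0)=1$. This contradiction proves the claim and Theorem \ref{local}.

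\section{Pointwise bound on curvature} \label{seccurv}

For part (i) of Theorem \ref{jacobian} we make the choice of scale in Proposition \ref{liouville} quantitative. In this section and the next, constants depend only on $(Y,\ghat)$ and the order of differentiation. Let $\delta=\delta(n,\varepsilon_0)$ be given by Proposition \ref{entropy}, with $\varepsilon_0$ as in (c).

Fix $(x_0,t_0)$ with $t_0>0$ and $J_0=J(x_0,t_0)>0$, and base the conjugate heat kernel there. Put $s=\min(1,t_0)$. By cutting off normal coordinates, choose a smooth map $\psi:Y\to\R^n$ with $\|\psi\|_{C^3}\le C$ whose differential at $\Phi(x_0,t_0)$ is an isometry. Let $F=\psi\circ\Phi$, and define $a$, $E$ and $H$ by (\ref{matrices}). The singular values of $d\Phi$ are at most $1$ and their product is $J$, so each is at least $J$. Hence
\begin{equation} \label{Ebounds}
E(\tau)\le CI, \qquad E(0)\ge J_0^2\,I, \qquad \det E(0)=J_0^2.
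\end{equation}

The map $F$ need not solve the heat equation, and we now estimate the error. Let $\kappa\ge0$ be an upper bound for the sectional curvature of $\ghat$. The Bochner formula for (\ref{coupled}) gives
\begin{equation} \label{bochnermap}
\Box|d\Phi|^2\le-2|\nabla d\Phi|^2+2\kappa|d\Phi|^4.
\end{equation}
Since $|d\Phi|^2\le n$, integrating with the help of (\ref{duality}) yields
\begin{equation} \label{energy}
\int_0^s\int|\nabla d\Phi|^2\,d\nu_\tau\,d\tau\le C.
\end{equation}
By the chain rule $\Box F^i=-\tr_h\Phi^*(\nhat^2\psi^i)$, and so $|\nabla\Box F|\le C(1+|\nabla d\Phi|)$. Combining (\ref{duality}), (\ref{bochner}), (\ref{energy}) and the Cauchy-Schwarz inequality, we obtain
\begin{equation} \label{Eprime}
E'=2H+P, \qquad\textrm{where}\quad \int_0^\tau|P|\le K_1\sqrt\tau \quad\textrm{for } \tau\le s,
\end{equation}
for a constant $K_1$.

Let $\tau_0=c_0J_0^4s$, where $c_0\le1/2$ is so small that $K_1\sqrt{c_0}\le1/2$ and $2nc_0\le\delta$. Since $H\ge0$, it follows from (\ref{Ebounds}) and (\ref{Eprime}) that $E\ge\frac12J_0^2I$ on $[0,\tau_0]$. Consequently $\int_0^{\tau_0}|\tr(E^{-1}P)|\,d\tau\le n$, and
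\begin{equation} \label{logdet}
\int_0^{\tau_0}2\tr(E^{-1}H)\,d\tau\le\log\frac{\det E(\tau_0)}{\det E(0)}+n\le\log\frac{K_2}{J_0^2}
\end{equation}
for a constant $K_2\ge2$.

Set $\tau_1=\tau_0(J_0^2/K_2)^{1/\delta}$. The right hand side of (\ref{logdet}) equals $\int_{\tau_1}^{\tau_0}\delta\,d\tau/\tau$. Hence there is $\tau\in[\tau_1,\tau_0]$ at which $2\tau\tr(E^{-1}H)\le\delta$. Since $R\ge-n/(2t)$ and $\tau\le c_0t_0\le t_0/2$, we also have
\[
2\tau R(\cdot,t_0-\tau)\ge-2nc_0\ge-\delta.
\]
Proposition \ref{entropy} now gives $\cN(\tau)\ge-\varepsilon_0$. Put $\alpha=2+1/\delta$, which depends only on $n$, and
\[
\sigma=\varepsilon_0\sqrt{\tau_1}=c\,J_0^{\alpha}\sqrt s\le1.
\]
By (c),
\begin{equation} \label{curvball}
|\Rm|\le\sigma^{-2}\quad\textrm{on } B_{h(t_0)}(x_0,\sigma)\times[t_0-\sigma^2,t_0].
\end{equation}
As $\sigma=c\rho(x_0,t_0)$, this proves (i).

\section{Higher derivative estimates} \label{sechigh}

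Part (ii) of Theorem \ref{jacobian} follows from (\ref{curvball}) by the maximum principle. We use the method of Bernstein and Shi \cite{Shi}, with a test function of the form used by Sherman-Weinkove \cite[Section 4]{SW}.

Multiply $h$ and $\ghat$ by $\sigma^{-2}$, rescale time, and translate $t_0$ to $0$. We still have $|d\Phi|^2\le n$. Since $\sigma\le1$, the bounds on $\widehat{\Rm}$ and its derivatives persist. It suffices to bound $\nabla^m\Rm$ and $\nabla^md\Phi$ at $(x_0,0)$.

By (\ref{curvball}) and Shi's local estimates \cite{Shi, H1}, each $\nabla^m\Rm$ is bounded on $B_{h(0)}(x_0,1/2)\times[-1/4,0]$. Pulling back by the exponential map of $h(0)$, we may work on a cylinder $Q_\ell$, with $\ell=\ell(n)$, where $h(t)$ is uniformly equivalent to the Euclidean metric and has bounded Christoffel symbols.

Put $S_k=|\nabla^kd\Phi|^2$ and $\ell_k=2^{-k}\ell$. We show by induction that $S_m\le C$ on $Q_{\ell_m}$, the case $m=0$ being known. Let $D_t$ be the time derivative induced by the connection of $\ghat$. Differentiating (\ref{coupled}) and commuting derivatives gives
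\[
(D_t-\Delta)\nabla^kd\Phi=\sum_{i=0}^k\nabla^i\Rm*\nabla^{k-i}d\Phi+\sum\nhat^l\widehat{\Rm}*\nabla^{k_1}d\Phi*\cdots*\nabla^{k_{l+3}}d\Phi,
\]
where $l+k_1+\cdots+k_{l+3}=k$ in the last sum. For $k\ge1$, each term contains $\nabla^kd\Phi$ at most once. So if $S_0,\ldots,S_{m-1}$ are bounded on $Q_{\ell_{m-1}}$, then on that cylinder
\[
\Box S_{m-1}\le-2S_m+C, \qquad \Box S_m\le-2S_{m+1}+CS_m+C.
\]
Take a cut-off function $\eta$ which equals $1$ on $Q_{\ell_m}$ and vanishes near the parabolic boundary of $Q_{\ell_{m-1}}$, with $|\nabla\eta|+|\Box\eta|\le C$. Since
\[
2|\langle\nabla\eta^2,\nabla S_m\rangle|\le2\eta^2S_{m+1}+CS_m,
\]
we have, for a sufficiently large constant $K$,
\[
\Box(\eta^2S_m+KS_{m-1})\le(C-2K)S_m+C(1+K)\le C(1+K).
\]
The maximum principle bounds $\eta^2S_m+KS_{m-1}$. This closes the induction, and undoing the scaling gives (ii).

\section{Proof of Corollary \ref{volume}} \label{secvol}

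Multiplying $\ghat$ by a constant does not change (\ref{rdf}), so we may assume that $N=1$. Then $v\ge1$ and $\ghat\le g\le v^2\ghat$. Let $h$ and $\Phi$ be as in (\ref{coupled}), with $\Phi_0$ the identity. Theorem \ref{jacobian} applies on $[0,T']$ for every $T'<T$, with $J=(1/v)\circ\Phi$. We push its conclusions forward by $\Phi_t$, so that $\rho=v^{-\alpha}\min(1,\sqrt t)$.

Let $X=\Gamma-\hat\Gamma$. Let $D$ be the connection which acts on lower indices by the Levi-Civita connection of $g$, and on upper indices by that of $\ghat$. Then $\nabla^{k+1}d\Phi$ corresponds to $-D^kX$, whose $k+2$ lower indices are measured with $g$. Measuring them with $\ghat$ instead, we get
\[
|D^kX|_{\ghat}\le Cv^{k+2}\rho^{-k-1}\le C(v^2/\rho)^{k+1}.
\]
Now $\nhat g=X*g$ and $\nhat D^kX=D^{k+1}X+X*D^kX$, where no metric is used in the contractions. By induction, $\nhat^mg$ is a sum of terms $g*D^{k_1}X*\cdots*D^{k_l}X$ with $\sum(k_i+1)=m$. Thus $|\nhat^mg|_{\ghat}\le Cv^2(v^2/\rho)^m$, which gives (i) with $\beta=\alpha+4$.

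For the remaining parts we allow constants to depend on the solution. By (i) and (\ref{system}), on $M\times[T/2,T)$ we have
\[
|\nhat\log v|_{\ghat}+|\partial_t\log v|\le Cv^{2\beta}.
\]
Hence $u=v^{-2\beta}$ is Lipschitz in space and time there, and extends continuously to $t=T$. Let $\Sigma$ be the zero set of $u(\cdot,T)$. On compact subsets of $M\setminus\Sigma$ the function $v$ is bounded up to time $T$. By (i) and (\ref{system}), $g(t)$ converges smoothly there to a metric. If $\Sigma$ is empty, short-time existence extends the flow past $T$.

Suppose that $\Sigma$ is not empty, and put $\gamma=1/(2\beta)$. The Lipschitz bound for $u$ gives
\begin{equation} \label{vlower}
v(x,t)\ge c\,\big(d_{\ghat}(x,\Sigma)+T-t\big)^{-\gamma}\quad\textrm{on } M\times[T/2,T).
\end{equation}
On the other hand $\int v\,dV_{\ghat}=\vol(M,h(t))$ is bounded, because the scalar curvature of $h(t)$ is bounded below. Letting $t\to T$ in (\ref{vlower}), we see that the $s$-neighborhood of $\Sigma$ has $\ghat$-volume at most $Cs^\gamma$. This proves (ii).

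Finally, integrating the $p$th power of (\ref{vlower}) over a ball of radius $T-t$ centered on $\Sigma$ gives $\int v^p\,dV_{\ghat}\ge c(T-t)^{n-p\gamma}$ for $t$ near $T$. This is unbounded if $n/\gamma<p<\infty$, and (iii) follows.

\section{Proof of Corollary \ref{torus}} \label{sectorus}

Here all constants depend only on $n$. Let $\ghat$ be the standard metric on $\R^n/\Z^n$, and evolve the given map by the harmonic map heat flow. This equation is linear, so the solution $\Phi$ exists on $[0,T)$. For each unit vector $\xi$, the function $|\nabla(\xi\cdot\Phi)|^2$ is globally defined, and it is a subsolution of the heat equation by (\ref{bochner}). Hence $\Phi_t^*\ghat\le h(t)$ for all $t$.

Let $q=2(\alpha+n+3)$. Fix a time $t$ satisfying (\ref{slow}), with a large constant to be determined, and write $V=\vol(M,h(t))$. As the degree is nonzero, $V\ge\int J\,dV_h\ge1$, and there is a point $x$ with $J(x,t)\ge1/V$. In particular we may assume that $t\ge1$.

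Let $k=\lceil\sqrt t\,\rceil$. On a finite cover of $M$, the maps $\Phi$ lift to $\R^n/k\Z^n$. After scaling lengths by $1/k$, the target is again $\R^n/\Z^n$ and our time becomes $t/k^2\in[1/4,1]$. We apply Theorem \ref{jacobian} and scale back, to find that at time $t$
\begin{equation} \label{hessdecay}
|\nabla d\Phi|\le CJ^{-\alpha}t^{-1/2}\quad\textrm{wherever } J>0.
\end{equation}
Since $|\nabla J|\le C|\nabla d\Phi|$, the function $J^{\alpha+1}$ is $Ct^{-1/2}$-Lipschitz on $(M,h(t))$. Let $L=KV^{n+1}$, where $K=K(n)\ge4$ is chosen below. If the constant in (\ref{slow}) is large compared to $K$, then $J\ge1/(2V)$ on the ball $B(x,L)$.

We claim that $B(x,L)=M$. If $B(y,1)\subset B(x,L)$, then on $B(y,1)$ the singular values of $d\Phi$ lie in $[1/(2V),1]$. Every geodesic of length $1/(4V)$ starting at $\Phi(y)$ therefore lifts to a curve of length at most $1/2$ starting at $y$. Thus the image of $B(y,1)$ contains a ball of radius $1/(4V)$, and $\vol B(y,1)\ge cV^{-n}$ because $J\le1$. If $B(x,L)\ne M$, a minimizing geodesic of length $L$ from $x$ passes through the centers of at least $L/4$ disjoint balls of this kind. Then $V\ge cLV^{-n}/4=cKV/4$, which is false for large $K$. This proves the claim.

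It follows that $\Phi_t$ is a covering map, and we may use it to identify $M$ with $\R^n/\Lambda$ for a lattice $\Lambda\subset\Z^n$. In these coordinates $a=h(t)^{-1}$ satisfies $a\ge(2V)^{-2}I$, and by (\ref{hessdecay}),
\[
|a-a(x)|\le CLV^\alpha t^{-1/2}\le CV^{\alpha+n+1}t^{-1/2}.
\]
Let $h_*$ be the constant metric which agrees with $h(t)$ at $x$. Given $\varepsilon_1=\varepsilon_1(n)>0$, our choice of $q$ and a large constant in (\ref{slow}) ensure that $|h(t)-h_*|_{h_*}\le\varepsilon_1$.

Now let $g$ be the Ricci-DeTurck flow starting from $h(t)$ with background $h_*$, and take norms with respect to $h_*$. If $\varepsilon_1$ is small, then as long as $|g-h_*|\le2\varepsilon_1$, equation (\ref{system}) gives
\[
(\partial_t-g^{ij}\partial_i\partial_j)|g-h_*|^2\le-(1-C\varepsilon_1)|\partial g|^2\le0.
\]
So the bound $|g-h_*|\le\varepsilon_1$ is preserved. We apply Theorem \ref{local} on the universal cover and let $r\to\infty$. It shows that $g$ exists for all time and that $\partial^mg\to0$ for every $m\ge1$. Hence $T=\infty$, and along a sequence of times $g$ converges smoothly to a flat metric.

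By Guenther-Isenberg-Knopf \cite{GIK}, every flat metric on a torus has a neighborhood in the smooth topology from which the Ricci flow converges to a flat metric. Since the time slices of $h$ are isometric to those of $g$, the flow $h$ converges to a flat metric, as required.

\end{document}
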